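\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calI}{\mathcal I}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\calW}{\mathcal W}
\newcommand{\calY}{\mathcal Y}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frt}{\mathfrak t}
\newcommand{\frs}{\mathfrak s}
\newcommand{\frX}{\mathfrak X}
\newcommand{\pH}{{}^p\!H}
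\newcommand{\pD}{{}^p\!D}
\newcommand{\Pbar}{\overline{\calP}}
\newcommand{\Mrec}{M^{\mathrm{rec}}}
\newcommand{\sg}{\mathrm{sg}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{cons}[subsubsection]{Construction}
\numberwithin{equation}{section}

\title[Moments in the genus aspect]{Moments of class group $L$-functions\\ in the genus aspect}
\author{Claude}
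\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith, with a power saving, for the $L$-functions of the unramified characters of a single curve of large genus. The finite field is fixed, and is large in terms of the order of the moment. The gonality is assumed to grow linearly with the genus, as it does for modular curves and class field towers. The proof rests on a vanishing theorem for stalks of convolutions on the Jacobian, and on an exponential bound for their dimensions which holds for all curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge2$ over $\FF_q$. The $L$-functions of the characters of $\Pic(X)$ are the function field version of the class group $L$-functions of \cite{DFI}. The recipe of \cite{CFKRS}, transported to function fields as in \cite{AK}, predicts all their moments. This family is thin: up to twist it has about $q^g$ members, while its conductor is $q^{2g-2}$.

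In this paper we prove the prediction when $q$ is fixed and $g\to\infty$, for curves of large gonality. There is no average over $X$. Throughout, $\gamma$ is the gonality of $X$ over an algebraic closure $\FF$ of $\FF_q$, and $J$ is the Jacobian. We fix $k\ge1$. The letters $C$ and $c$ denote positive constants which depend only on $k$ and may change from line to line.

\subsection{Main results}

\subsubsection{The moment formula}
Give the group of unitary characters of $\Pic(X)$ its Haar probability measure. Let $\frX$ be the set of characters that are nontrivial on $J(\FF_q)$. It is a finite union of circles, so integration over $\frX$ includes the average along the critical line. For $x=q^{-\alpha}$ put
\[
\calL(x,\chi)=L(\tfrac12+\alpha,\chi)=\sum_{D\ge0}\chi(D)(x/\sqrt q)^{\deg D}.
\]
Let $s=(s_1,\dots,s_{2k})$ consist of $k$ entries $+1$ and $k$ entries $-1$. The shifted $2k$-th moment is
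\[
M(x)=\int_{\frX}\prod_{i=1}^{2k}\calL(x_i,\chi^{s_i})\,d\chi .
\]
A \emph{label} is a subset $I\subset\{1,\dots,2k\}$ with $\sum_{i\in I}s_i=0$. Let $\calI$ be the set of labels. For $I\in\calI$, define $(s^I,x^I)$ by replacing $(s_i,x_i)$ with $(-s_i,x_i^{-1})$ for $i\in I$, and put $x_I=\prod_{i\in I}x_i$. The recipe predicts the main term
\[
\Mrec(x)=\sum_{I\in\calI}x_I^{2g-2}Z(s^I,x^I),\qquad
Z(s,x)=\sum_{\substack{D_i\ge0\\ \sum s_iD_i=0}}\ \prod_i(x_i/\sqrt q)^{\deg D_i}.
\]
Here $Z$ is understood by meromorphic continuation. The poles cancel in the sum over $I$ (Lem.~\ref{l:Z}).

\begin{tha}[see Sec.~\ref{ss:proofA}]
There are $C,c>0$, depending only on $k$, with the following property. If $\mathrm{char}\,\FF_q>2k$, $q\ge C$ and $\gamma\ge C\log g$, then for $|x_1|=\dots=|x_{2k}|=1$,
\[
|M(x)-\Mrec(x)|\le C^gq^{-c\gamma}.
\]
In particular, if $\gamma\ge\epsilon g$, and $q$ and $g$ are large in terms of $k$ and $\epsilon$, then the error is at most $q^{-c\epsilon g/2}$.
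\end{tha}

On each circle of $\frX$ the mean of $|\calL(1,\chi)|^{2k}$ is at least $1$. So $M(1,\dots,1)\ge1/2$, and the last bound is a true power saving.

Some hypothesis on $\gamma$ is needed, since hyperelliptic curves give a symplectic family. We prove nothing for bounded gonality or for small $q$, and our exponent $c$ is far from the conjectured square root cancellation.

\subsubsection{Curves of linear gonality}
If $X$ is defined over a subfield $\FF_{q_0}$, then
\[
\#X(\FF_{q_0})\le(q_0+1)\gamma .
\]
This is a variant of Ogg's point counting bound (cf.\ \cite{Po}). To see it, let $f\in\FF(X)$ have degree $\gamma$, and let $f'$ be its conjugate under the Frobenius of $\FF/\FF_{q_0}$. The map $(f',f^{q_0}):X\to\PP^1\times\PP^1$ sends $X(\FF_{q_0})$ into the diagonal. It does not send $X$ into the diagonal, because $\deg f'\neq\deg f^{q_0}$. The pull-back of the diagonal has degree $(q_0+1)\gamma$.

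Thus Th.~A gives a power saving for any sequence of curves with $\#X(\FF_{q_0})\gg g$ in characteristic $>2k$, after one fixed extension of the constants. Examples are the reductions of the modular curves $X_0(n)$ \cite{TVZ} and the class field towers of \cite{Se}.

\subsubsection{The geometric results}
The coefficients of $M$ are governed by the fibers of the addition map
\[
\sigma:\calS=\prod_i\Sym^{a_i}X\to J,\qquad(D_i)\mapsto\sum s_i[D_i],
\]
where $\sum s_ia_i=0$. Put $|a|=\sum a_i$. In Sec.~\ref{ss:dec} we modify the constant sheaf on $\calS$ at a finite set $B$ of points of $X$. We obtain a perverse sheaf $\calT$, and we say what it means for the modification to \emph{kill} a label.

\begin{thb}[see Th.~\ref{th:van}]
Suppose that $\mathrm{char}\,\FF>2k$, $|B|+1\le c\gamma$ and $|a|\ge\gamma$, and that the nonempty labels are killed at distinct points. Then the stalk of ${}^p\tau_{\le0}\sigma_*\calT$ at $0\in J$ vanishes in degrees $>-c\gamma$.
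\end{thb}

\begin{thc}[see Prop.~\ref{p:betti}]
For every curve $X$ over $\FF$ and all $a_i\le3g$, the sum of the Betti numbers of any fiber of $\sigma$ is at most $C^g$.
\end{thc}

\subsection{Earlier work}
When $X$ is fixed and $q\to\infty$, the equidistribution theorems of Forey, Fres\'an and Kowalski \cite{FFK} apply to this family. They identify the random matrix term, but not the lower order terms, and they do not allow $q$ to stay fixed. We know of no earlier asymptotic formula for the high moments of this family with $q$ fixed.

For quadratic characters and large fixed $q$, the moment conjecture was proved by homological stability in \cite{BDPW,MPPRW}. For Dirichlet characters to one modulus, the fourth moment was computed in \cite{Ta,AY}. Sawin \cite{Saw1} reduced all moments in a unitary family over $\FF_q(T)$ to a vanishing hypothesis. We borrow from him the multiplication by a Vandermonde factor.

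Shende and Tsimerman \cite{ST} and Sawin \cite{Saw2} combine high degree cohomology with exponential Betti bounds, for intersections of theta loci in hyperelliptic Jacobians. We follow this pattern. Th.~C is an analogue of their Betti bound for arbitrary curves, and its proof uses the main theorem of \cite{Saw2}.

\subsection{Organization of the paper and remarks on the proofs}
In Sec.~\ref{s:sheaves} we introduce the sheaves, prove their functional equation, and prove Th.~C. In Sec.~\ref{s:zeros} we show that the zeros of most differentials on $X$ satisfy no small relation in $J$.

In Sec.~\ref{s:van} we prove Th.~B. We microlocalize at $0\in J$, in the sense of Sato and Verdier (see \cite{KS,Ve}). The result is a perverse sheaf on a finite cover of $H^0(X,K_X)$, in which each zero of a differential carries a label. Killing a label makes this sheaf a $*$-extension across the locus where many zeros with that label meet at one point. Artin's vanishing theorem then applies.

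In Sec.~\ref{s:mom} we prove Th.~A. A partition of unity writes $M$ as a sum of modified moments, in each of which at most one label survives. By Th.~B, each of these is close to a single diagonal series.

App.~\ref{s:app} collects the facts about nearby cycles that we use. Sheaves are $\Ql$-sheaves and functors are derived. Varieties are over $\FF$, except in Sec.~\ref{s:mom}. We often use that $\gamma\le g+1$, and that $h^0(K_X-E)=g-\deg E$ for $E\ge0$ of degree $<\gamma$.

\section{Sheaves on the Jacobian}\label{s:sheaves}

In this section we attach perverse sheaves to $L$-functions with finitely many modified Euler factors.

\subsection{Decorations}\label{ss:dec}
Let $B\subset X$ be a finite set, viewed as a reduced divisor. Put $N=2g-2+|B|$, and assume $0\le a_i\le N$. The divisors $H_b=\{D\ge b\}\subset\Sym^{a_i}X$, for $b\in B$, have normal crossings. Let $j_b$ be the inclusion of the complement of $H_b$.

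\begin{cons}
A \emph{decoration} is a family $\frt=(\frt_{i,b})$ of symbols in $\{1,0,!,*\}$. To these four symbols we attach the complexes
\[
\Ql,\qquad\overline{\mathbb Q}_{\ell,H_b},\qquad j_{b!}\Ql,\qquad j_{b*}\Ql
\]
on $\Sym^{a_i}X$. Let $\calT_i$ be their tensor product over $b\in B$, shifted by $a_i-\#\{b:\frt_{i,b}=0\}$. This is a perverse sheaf. Let $\calK_i$ be its direct image on $\Pic^{a_i}$. Put $\calT=\boxtimes_i\calT_i$ and $\calK=\sigma_*\calT$.

The \emph{dual} of a symbol is defined by $1\leftrightarrow0$ and $!\leftrightarrow*$. For a label $I$, we obtain new data $(s^I,a^I,\frt^I)$ as follows: for $i\in I$, replace $s_i$ by $-s_i$, $a_i$ by $N-a_i$, and each $\frt_{i,b}$ by its dual. Objects built from these data get a superscript $I$. The labels for $s^I$ are the symmetric differences $I'\triangle I$ with $I'\in\calI$.
\end{cons}

\begin{defn}\label{d:kill}
The label $I$ is \emph{killed at} $b$ if there is a sign $\pm$ such that $\frt^I_{i,b}=\,!$ for all $i$ with $s_i^I=\mp1$, and $\frt^I_{i,b}=0$ for some $i$ with $s^I_i=\pm1$.
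\end{defn}

In that case the factor of $\calT^I$ attached to $b$ has zero stalk at every $(D_i)$ with $\sum s_i^I\ord_bD_i=0$.

\subsection{Perversity and the functional equation}
Call a complex on a component of $\Pic$ \emph{quasi-constant} if all composition factors of its perverse cohomology sheaves are constant.

\begin{lemma}\label{l:perv}
For $j\neq0$, the sheaves $\pH^j\calK_i$ and $\pH^j\calK$ are quasi-constant.
\end{lemma}
\begin{proof}
The sheaf $\calT_i$ is a successive extension of constant perverse sheaves on intersections of the $H_b$, and these intersections are symmetric powers of $X$. Let $\calA_a$ be the direct image on $\Pic^a$ of $\Ql[a]$ on $\Sym^aX$. Convolution preserves quasi-constant complexes. By induction on the number of factors, it is enough to treat $\calA_a*\calG$ with $\calG$ perverse.

Fix $p\in X$. Up to a translation, the Gysin triangle for $H_p$ gives a map $\calA_{a-1}*\calG[-1]\to\calA_a*\calG$. Its cone is the direct image of a perverse sheaf under the affine morphism $\Sym^a(X-p)\times\Pic\to\Pic$, so it lies in $\pD^{\le0}$. Hence $\pH^j(\calA_{a-1}*\calG)\cong\pH^{j+1}(\calA_a*\calG)$ for $j\ge1$. For $a\ge2g-1$ the complex $\calA_a$ is quasi-constant. This proves the claim for $j>0$, and duality gives it for $j<0$.
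\end{proof}

\begin{lemma}\label{l:fe}
Let $i\in I$, and identify $\Pic^{a_i}$ with $\Pic^{N-a_i}$ by $L\mapsto K_X(B)\otimes L^{-1}$. Then $\pH^0\calK_i$ and $\pH^0\calK_i^I$ are isomorphic in the category of perverse sheaves modulo quasi-constant ones.
\end{lemma}
\begin{proof}
Choose reduced divisors $\Delta,\Delta'$ of large degree, disjoint from each other and from $B$. Using a Poincar\'e bundle, we get vector bundles on $\Pic^{a_i}$ with fibers
\[
V=H^0(L(\Delta))\ \subset\ E=L(\Delta)|_{\Delta+B+\Delta'}.
\]
By Serre duality, with $L'=K_X(B)\otimes L^{-1}$, the annihilator of $V$ is
\[
V^\perp=H^0(L'(\Delta'))\ \subset\ E^*=L'(\Delta')|_{\Delta+B+\Delta'}.
\]
The bundle $E$ is a sum of line bundles indexed by points. On each of them put the sheaf attached to a symbol, with the zero section in the role of $H_b$. We use $0$ along $\Delta$, $\frt_{i,b}$ along $B$, and $1$ along $\Delta'$. Let $\calE$ be the resulting external product.

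The Fourier transform on a line bundle replaces each symbol by its dual, up to shift. So $\widehat\calE$ is the analogous complex for $L'$ and $\frt^I$. By \cite[\S1.2]{La}, the $!$-direct images of $\calE|_V$ and $\widehat\calE|_{V^\perp}$ on $\Pic^{a_i}$ agree up to shift.

The zero section of $V$ contributes a quasi-constant complex. Away from it, $\calE|_V$ is a shift of the pull-back of $\calT_i$ to a $\GG_m$-torsor over $\Sym^{a_i}X$. By Lem.~\ref{l:perv}, modulo quasi-constant sheaves, the first direct image has perverse cohomology only in two consecutive degrees, and both are $\pH^0\calK_i$. The same holds for the second direct image and $\pH^0\calK_i^I$.
\end{proof}

\subsection{Betti numbers}
Let $\theta$ be the class of the theta divisor.

\begin{lemma}\label{l:mult}
If $Z\subset J$ is an effective cycle of dimension $i$ and $y\in J$, then $\mult_yZ\le Z\cdot\theta^i/i!$.
\end{lemma}
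\begin{proof}
We may assume that $Z$ is integral and $i\ge1$. Fix $p\in X$ and normalize the Poincar\'e bundle along $p$. Let $\calE$ be the bundle on $\Pic^{2g-1}$ with fiber $H^0(L)^*$. It has rank $g$, it is ample, and numerically $c_i(\calE)=\theta^i/i!$ \cite[Ch.~VII]{ACGH}. Evaluation at $p$ is a section of $\calE$ which vanishes only at $K_X+p$. The zero is simple because $c_g(\calE)=1$. Translate it to $y$.

On the blow-up of $J$ at $y$, with exceptional divisor $F$, the section makes $\calO(F)$ a subbundle of $\calE$. The quotient $\mathcal Q$ is nef. For the strict transform $\widetilde Z$, the positivity theorem of \cite{FL} gives
\[
0\le c_i(\mathcal Q)\cdot\widetilde Z=c_i(\calE)\cdot Z+(-F)^i\cdot\widetilde Z=Z\cdot\theta^i/i!-\mult_yZ.\qedhere
\]
\end{proof}

\begin{prop}\label{p:betti}
Suppose $|B|\le g$ and $a_i\le3g$, and let $y\in J$. Let $\calA$ run over the composition factors of all the $\pH^j\calK$, with multiplicity. Then
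\[
\sum_{\calA}\big(\dim H^*(\calA_y)+\dim H^*(J,\calA)\big)\le C^g .
\]
\end{prop}
\begin{proof}
The sheaf $\calT$ has at most $2^{2k|B|}$ composition factors, each constant on a product of symmetric powers. So we may assume $\calT=\Ql[n]$, where $n=\dim\calS$. Here we drop the condition $\sum s_ia_i=0$ and identify the target of $\sigma$ with $J$.

By the decomposition theorem, $\calK$ is a direct sum of shifted simple perverse sheaves. Hence the terms $\dim H^*(J,\calA)$, and the ranks of the constant summands, add up to at most $2\dim H^*(\calS)\le C^g$. By Lem.~\ref{l:perv}, it remains to bound the stalk of $\calA=\pH^0\calK$.

We have $T^*J=J\times\frh$ with $\frh=H^0(K_X)$. Let $\overline{CC}(\calA)$ be the closure in $J\times\PP(\frh\oplus\FF)$ of the characteristic cycle of $\calA$; for $\ell$-adic sheaves this is defined by reduction mod $\ell$ \cite{UYZ}. For $i<g$, intersect it with a general $\PP^i\subset\PP(\frh)$ and push forward to $J$. For $i=g$, just push forward. We get effective cycles $Z_i$ of dimension $i$. Sawin's theorem \cite[Th.~1.4]{Saw2} states that
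\[
\dim H^{-i}(\calA_y)\le\mult_yZ_i .
\]

Saito's theorem \cite{Sai} states that characteristic cycles commute with direct image under a morphism of smooth projective varieties, provided that the direct image of the singular support has dimension at most that of the target. In our case this direct image is
\[
\{(\sigma(D_\bullet),\omega):\omega=0,\text{ or }D_i\le\dv\omega\text{ for all }i\},
\]
which has dimension at most $g$. So $\overline{CC}(\calK)$ is the direct image of the localized top Chern class of $\Omega^1_\calS\boxtimes\calO(1)$ defined by $d\sigma$. Therefore $Z_i$ has class $\sigma_*c_{n-i}(\Omega^1_\calS)$. When $i=g$ there is a correction of at most $C^g[J]$ from the other $\pH^j\calK$. By Lem.~\ref{l:mult}, it is enough to bound the numbers $c_{n-i}(\Omega^1_\calS)\cdot\sigma^*\theta^i/i!$.

On $\Sym^aX$, the classes $h=[H_p]$ and $\theta$ are nef. By \cite[Ch.~VII]{ACGH},
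\[
c(T)=(1+h)^{a-g+1}e^{-\theta/(1+h)},\qquad h^{a-j}\theta^j/j!=\tbinom gj .
\]
These formulas come from Riemann--Roch and Poincar\'e's formula, and hold numerically in any characteristic. The coefficient of $h^u\theta^v/v!$ in $c(T)$ is at most $C^g$ in absolute value for $u,v\le3g$. Moreover $2k\sum_i\theta_i-\sigma^*\theta$ is nef, where $\theta_i$ comes from the $i$-th factor. Expanding and bounding each term gives $C^g$.
\end{proof}

\section{Zeros of differentials}\label{s:zeros}

In this section we use the gonality to remove a small set of exceptional differentials.

\subsection{The Clifford index}
For a divisor $A$ put
\[
\Cliff(A)=\deg A-2h^0(A)+2=g+1-h^0(A)-h^0(K_X-A).
\]
In characteristic zero, the next lemma is weaker than a theorem of Coppens and Martens \cite{CM}.

\begin{lemma}\label{l:cliff}
If $A$ and $K_X-A$ are effective, then
\[
\Cliff(A)\ge\min(\deg A,\ 2g-2-\deg A,\ \gamma/2-1).
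\]
\end{lemma}
\begin{proof}
We may assume $h^0(A),h^0(K_X-A)\ge2$. Put $\kappa=\Cliff(A)\ge0$. Among effective divisors with degree $\le g-1$, $h^0\ge2$ and $\Cliff\le\kappa$, choose $G$ of least degree. Put $r=h^0(G)-1$.

Suppose $r\ge\kappa+2$. We have $h^0(K_X-G)\ge h^0(K_X-2G)+r$. This is Hopf's lemma if $h^0(K_X-2G)>0$, and follows from $\deg G\le g-1$ otherwise. Hence some $G'\in|K_X-G|$ contains a given subdivisor of $G$ of degree $\kappa+1$, but does not contain $G$. Let $G''=\min(G,G')$. Then $\max(G,G')\sim K_X-G''$, so
\[
h^0(G'')+h^0(K_X-G'')\ge h^0(G)+h^0(G').
\]
Thus $\Cliff(G'')\le\kappa<\deg G''$, which forces $h^0(G'')\ge2$. This contradicts the choice of $G$.

So $r\le\kappa+1$. Removing $r-1$ general points from $|G|$ gives $\gamma\le\deg G-r+1\le\kappa+r+1\le2\kappa+2$.
\end{proof}

\subsection{Exceptional differentials}
From now on we assume
\begin{equation}\label{eq:T}
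\mathrm{char}\,\FF>2k,\qquad T:=\lfloor\gamma/100k^2\rfloor\ge3|B|+3 .
\end{equation}
For $0\ne\omega\in\frh=H^0(K_X)$, put $\Omega=\dv\omega+B$. Let $\Omega^\sg$ be the part of $\Omega$ supported on $B$ and on the multiple zeros of $\omega$.

\begin{prop}\label{p:exc}
There is a closed cone $\calD\subset\frh$ of codimension at least $T/3$ such that, for $\omega\notin\calD$:
\begin{enumerate}
\item $\deg\Omega^\sg\le T$;
\item no nonzero divisor $\sum m_pp$ with $|m_p|\le k\ord_p\Omega$ is principal.
\end{enumerate}
\end{prop}
\begin{proof}
We bound the dimension of the locus in $|K_X|$ where each condition fails, and take the closure.

If (1) fails, then $\dv\omega$ contains a divisor $E$ of degree $T-|B|$ or $T-|B|+1$ whose points outside $B$ are all multiple. Such $E$ move in dimension at most $\deg E/2$, and each imposes $\deg E$ conditions. So the codimension is at least $T/3$.

Suppose that (1) holds and that $\sum m_pp$ violates (2). Its positive and negative parts have degree at least $\gamma$. Let $P=\Omega-\Omega^\sg$, a reduced divisor. Write $P=P_++P_-$, where $P_+$ consists of the points with $m_p>0$. Both $P_+$ and $P_-$ have degree at least $\gamma/k-T$. By Lem.~\ref{l:cliff}, $\Cliff(P_+)\ge\gamma/3k$.

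Fix $\Omega^\sg$ and all the coefficients $m_p$. The points of $P$ then move in a fiber of the map $(p)_{p\in P}\mapsto(\sum p,\sum m_pp)$ to $\Pic\times\Pic$. For $A\le P$ let
\[
\calV(A)=\ker\Big(\bigoplus_{p\in A}T_pX\to H^1(\calO_X)\Big),\qquad\dim\calV(A)=h^0(A)-1 .
\]
Put $\calV=\calV(P)$. The tangent space of the fiber is $\calW=\{v\in\calV:mv\in\calV\}$, where $m$ acts diagonally. Let $\rho=\dim\calV/\calW$.

The vectors $v$ with $v,mv,\dots,m^{2k}v\in\calV$ form a subspace of codimension at most $2k\rho$ in $\calV$. The integers in $[-k,k]$ are distinct in $\FF$, so by interpolation these vectors lie in $\calV(P_+)\oplus\calV(P_-)$. Hence
\[
\dim\calV-2k\rho\le h^0(P_+)+h^0(K_X-P_+)-2\le g-1-\gamma/3k .
\]
Since $\dim\calV\le g-1$, it follows that $\dim\calW\le g-1-\gamma/6k^2$. Letting $\Omega^\sg$ move adds at most $T$ to the dimension. The codimension is therefore at least $\gamma/6k^2-T\ge T$.
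\end{proof}

\section{The vanishing theorem}\label{s:van}

In this section we prove Th.~B. We keep the assumption \eqref{eq:T}.

\begin{theorem}\label{th:van}
Suppose $|a|\ge\gamma$, and that the labels $I\ne\emptyset$ are killed at distinct points $b_I\in B$. Put $e=\lfloor T/6|\calI|\rfloor$, and assume $e\ge k$. Then the stalk at $0$ of $\calK'={}^p\tau_{\le0}\calK$ vanishes in degrees $>1-\lfloor e/k\rfloor$.
\end{theorem}

\subsection{Microlocalization}
We use the functors $\Phi_W$ of App.~\ref{s:app}.

\begin{cons}
Choose a Zariski neighborhood $U$ of $0\in J$ and an \'etale map $u:U\to\frh^*$ with $u^{-1}(0)=\{0\}$ and $du_0=\mathrm{id}$. On $\sigma^{-1}(U)\times(\frh-0)$ put
\[
W=\langle\omega,u\circ\sigma\rangle,\qquad\mu=\Phi_W(\calT\boxtimes\Ql[g]).
\]
The sheaf $\mu$ is perverse, and it is monodromic in $\omega$ by Lem.~\ref{l:sp}.
\end{cons}

\begin{lemma}\label{l:supp}
The sheaf $\mu$ is supported on
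\[
\calY=\{(D_\bullet,\omega):\omega\ne0,\ \sigma(D_\bullet)=0,\ D_i\le\Omega\text{ for all }i\}.
\]
To prove Th.~\ref{th:van}, it is enough to show that
\begin{equation}\label{eq:goal}
R\Gamma_c(\calY,\mu)\in D^{\le g+1-\lfloor e/k\rfloor}.
\end{equation}
\end{lemma}
\begin{proof}
The support lies in $\{\sigma=0\}$ by Lem.~\ref{l:sp}. Locally, $\calT$ is pulled back along the equations of the divisors $H_b$ through the given point. By Lem.~\ref{l:ns}, on the support $dW$ must kill the tangent space of the intersection of these divisors. Write $D_i=D_i'+\min(D_i,B)$. The derivative of $W$ in $D_i'$ is $\pm\omega|_{D_i'}$, so $D_i'\le\dv\omega$. This proves the first claim.

The complex $\calF'=\Phi_{\langle\omega,u\rangle}(\calK'\boxtimes\Ql[g])$ on $\{0\}\times\frh$ lies in $\pD^{\le0}$. By Lem.~\ref{l:sp}, $R\Gamma_c(\frh,\calF')=\calK'_0[-g]$. Its stalk at $\omega=0$ lies in degrees $\le0$. For $\omega\ne0$, quasi-constant complexes contribute nothing, by Lem.~\ref{l:ns}. So there $\calF'$ is the direct image of $\mu$, by Lem.~\ref{l:perv} and proper base change.
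\end{proof}

The map $\calY\to\frh-0$ is finite. Since $\mu$ is perverse, any locally closed subset $\calY'\subset\calY$ satisfies $R\Gamma_c(\calY',\mu)\in D^{\le\dim\calY'}$. In particular, subsets lying over $\calD$ satisfy the bound \eqref{eq:goal}.

For a label $I$, put $D_i^I=\Omega-D_i$ if $i\in I$, and $D_i^I=D_i$ otherwise. Then $\sum s_i^ID_i^I=\sum s_iD_i$. This identifies $\calY$ with $\calY^I$.

\begin{lemma}\label{l:switch}
Over $\frh-\calD$ we have $\mu\cong\mu^I$.
\end{lemma}
\begin{proof}
Let $\nu:\calY\to\prod_i\Pic^{a_i}\times(\frh-0)$ be the natural finite map. Over $\frh-\calD$ it is injective, by Prop.~\ref{p:exc}(2). So it is enough to compare $\nu_*\mu$ and $\nu_*\mu^I$. By proper base change,
\[
\nu_*\mu=\Phi_{W'}(\boxtimes_i\calK_i\boxtimes\Ql[g]),\qquad W'=\big\langle\omega,u\big(\textstyle\sum s_iL_i\big)\big\rangle .
\]
The function $W'$ is unchanged when we pass to the data attached to $I$. As a functor of each $\calK_i$, the right side is $t$-exact, and it kills constant sheaves by Lem.~\ref{l:ns}. Now apply Lem.~\ref{l:perv} and Lem.~\ref{l:fe}.
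\end{proof}

\subsection{Stratification by labels}
Let $\calY^\Delta\subset\calY$ be the closed subset where $\sum s_iD_i=0$ as a divisor. Its complement lies over $\calD$ by Prop.~\ref{p:exc}(2). So we only need to prove \eqref{eq:goal} for $\calY^\Delta$.

\begin{cons}
Fix a point of $\calY^\Delta$. A zero $p\notin B$ of $\omega$ is \emph{pure of label $I$} if $\ord_pD_i=\ord_p\Omega$ for $i\in I$ and $\ord_pD_i=0$ for $i\notin I$. Such an $I$ is automatically a label. The other zeros outside $B$ are \emph{mixed}; they are multiple zeros.

Let $\Omega_I$ be the part of $\Omega$ supported at the pure zeros of label $I$. If $I\ne\emptyset$, add to it $(\ord_{b_I}\Omega-\rho_I)b_I$, where
\begin{equation}\label{eq:rho}
\rho_I=\max\big(1,\ \max_i\ord_{b_I}D_i^I\big).
\end{equation}
Define the \emph{core} by
\[
\Omega_c=\Omega-\sum_I\Omega_I,\qquad D_{i,c}=D_i-\sum_{I\ni i}\Omega_I .
\]
Then $B\le\Omega_c\le\Omega^\sg$ and $0\le D_{i,c}\le\Omega_c$.

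The \emph{shape} $\frs$ of the point consists of the degrees $n_I=\deg\Omega_I$, the orders of $(\Omega_c,D_{i,c})$ at each point of $B$, and the unordered list of their orders at the $l$ mixed points. Let $\calY_\frs$ be the set of points of shape $\frs$.

Fix $\frs$, and order its list. Points $p_1,\dots,p_l\in X$ then determine a core. Let $\Pbar$ be the variety of tuples
\[
\big(p_1,\dots,p_l,(\Omega_I)_I,\omega\big)\in X^l\times\prod_I\Sym^{n_I}X\times(\frh-0)
\]
such that $\dv\omega+B=\Omega_c+\sum_I\Omega_I$. It is a $\GG_m$-torsor over a projective variety, and it has a finite map to $\calY^\Delta$. Let $\calP\subset\Pbar$ be the open subset where the $p_j$, the $\Omega_I$ and $B$ are pairwise disjoint, except that $\Omega_I$ may contain $b_I$. Finally, let $\calF$ be the extension by zero to $\Pbar$ of the pull-back of $\mu$ to $\calP$. It is monodromic and lies in $\pD^{\le0}$.
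\end{cons}

\begin{lemma}\label{l:strat}
To prove \eqref{eq:goal}, it is enough to show that $R\Gamma(\Pbar,\calF)\in D^{\le g-\lfloor e/k\rfloor}$ for each shape with $\deg\Omega_c\le T$.
\end{lemma}
\begin{proof}
Attach three integers to a shape. The first is
\[
\sum_{I\ne\emptyset}\sum_i\ord_{b_I}D_i^I+\sum_{b\in B-\{b_I\}}\ord_b\Omega .
\]
The second is the degree of the mixed part of $\Omega$, and the third is $-l$.

Points of $\calP$ have shape $\frs$. At a point of $\Pbar-\calP$ the triple is lexicographically larger. Indeed, a forbidden collision with $B$ increases the first integer. If there is none, a collision involving some $\Omega_I$ increases the second. If there is none of those either, two mixed points have collided, and the third increases.

Since $\Pbar\to\calY^\Delta$ is finite, the $\calY_\frs$ can be ordered so that they are the successive differences of a filtration by closed subsets. Shapes with $\deg\Omega_c>T$ lie over $\calD$. Up to a universal homeomorphism, $\calY_\frs$ is the quotient of $\calP$ by a finite group permuting the $p_j$. So $R\Gamma_c(\calY_\frs,\mu)$ is a direct summand of $R\Gamma_c(\Pbar,\calF)$. The latter is $R\Gamma(\Pbar,\calF)[-1]$ by \eqref{eq:torsor}.
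\end{proof}

\subsection{The local calculation}

\begin{prop}\label{p:costalk}
Let $I\ne\emptyset$ and $b=b_I$. On $\Pbar$ put $R=\Omega-\Omega_I$. Let $\xi\in\Pbar$ be a point with $\omega\notin\calD$ and $\ord_b\Omega_I\ge k\ord_bR$. Then the $!$-stalk of $\calF$ at $\xi$ is zero.
\end{prop}
\begin{proof}
By Lem.~\ref{l:switch} we may use $\mu^I$. In this proof we write $D_i,s_i,\calT,W$ for $D_i^I,s_i^I,\calT^I,W^I$. Then $D_i\le R$, and $\Omega_{I'}$ is a summand of $D_i$ exactly when $i\in I'\triangle I$.

Let $\calC$ be the finite set formed, at $\xi$, by $B$, the points $p_j$, and the points common to two of the $\Omega_{I'}$. The part of $\Omega$ supported on $\calC$ is contained in $\Omega^\sg$, so it has degree at most $T$. We work \'etale locally near $\xi$.

\medskip\noindent\emph{Step 1: removing the zeros outside $\calC$.}
Let $\Omega_{I'}^\circ$ be the part of $\Omega_{I'}$ outside $\calC$ at $\xi$. A nearby point of $\calS$ decomposes as
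\[
D_i=D_i^\calC+\sum_{I':\,i\in I'\triangle I}D_{i,I'},
\]
with $D_i^\calC$ near $\calC$ and $D_{i,I'}$ near $\Omega^\circ_{I'}$. For each $I'$, match the indices in $I'\triangle I$ of sign $+$ with those of sign $-$. For each matched pair $(i,j)$, take the differences of local coordinates of $D_{i,I'}$ and $D_{j,I'}$. Call the resulting vector of functions $\eta$.

Where $\eta=0$, the function $W$ equals $W^\calC=\langle\omega,u(\sum s_i[D_i^\calC])\rangle$. Hence
\[
W=W^\calC+\langle\eta,\zeta\rangle
\]
for some vector of functions $\zeta$. Where $\eta=0$ and $\sigma=0$, the block of $\zeta$ attached to a pair with $D_{i,I'}=D_{j,I'}=E$ is the covector $\omega|_E\in T^*_E\Sym^{\deg E}X$. It vanishes at $E=\Omega^\circ_{I'}$. Its derivative in $E$ there is multiplication by $\omega$,
\[
H^0(\calO(E)|_E)\to H^0(K_X|_E).
\]
This is invertible, since $\dv\omega-E$ is disjoint from $E$.

So $(D^\calC_\bullet,\omega,\eta,\zeta)$ are \'etale coordinates, and $\calT$ depends only on $D^\calC_\bullet$. By the K\"unneth formula and Lem.~\ref{l:sp}, $\mu^I$ is the sheaf $\Phi_{W^\calC}$ on the locus $\eta=\zeta=0$.

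\medskip\noindent\emph{Step 2: separating the points of $\calC$.}
Choose a local coordinate $\tau$ at each $p\in\calC$. The part of $D_i^\calC$ near $p$ is given by a monic polynomial $f_{i,p}(\tau)$. The polynomials
\[
F_p=\prod_{s_i=1}f_{i,p},\qquad G_p=\prod_{s_i=-1}f_{i,p}
\]
have the same degree $m_p$, and $\sum m_p\le kT<\gamma$. Since $W^\calC$ vanishes when $F_p=G_p$ for all $p$, we can write
\[
W^\calC=\sum_p\lambda_p(F_p-G_p).
\]
Here $\lambda_p$ is a functional on polynomials of degree $<m_p$, depending on $D_\bullet^\calC$ and linearly on $\omega$. Where all $F_p=G_p$, it is the derivative of the Abel--Jacobi map:
\begin{equation}\label{eq:lambda}
\lambda_p(\phi)=-\Res(\phi\,\omega/F_p),
\end{equation}
the residues being summed over the roots of $F_p$. As $\sum m_p<\gamma$, the map $\omega\mapsto(\lambda_p)_p$ is surjective. So, up to shift, $\mu^I$ is the smooth pull-back of $\boxtimes_p\Lambda_p$, where
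\[
\Lambda_p=\Phi_{\lambda_p(F_p-G_p)}(\calT_p\boxtimes\Ql).
\]
This sheaf lives on the space of all $((f_{i,p})_i,\lambda_p)$. The factor $\calT_p$ is defined by the symbols at $p$ if $p\in B$, and is constant otherwise.

\medskip\noindent\emph{Step 3: the structure of $\Pbar$.}
Let $\calR_p$ be the smooth local space which parametrizes the points $p_j$ near $p$ and the parts near $p$ of the $\Omega_{I'}$ with $I'\neq I$. A point of $\calR_p$ determines the $f_{i,p}$ and the equation $R_p$ of the part of $R$ near $p$. We have $F_p=G_p$ and $F_p\mid R_p^k$. Put $R_p'=R_p/\tau$ if $p\in B$, and $R'_p=R_p$ otherwise.

At $\xi$ the $\Omega_{I'}$ are disjoint outside $\calC$. So near $\xi$, the variety $\Pbar$ is the total space of the vector bundle on $\prod\calR_p$ whose fiber consists of the $\omega\in\frh$ divisible by every $R'_p$. Write $\omega=R'_pv_p\,d\tau$ near $p$. Let $\calJ_p\to\calR_p$ be the vector bundle of residue classes $v_p\bmod R_p^k$. The map $\Pbar\to\prod\calJ_p$ is smooth at $\xi$, because $(k+1)T<\gamma$.

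By \eqref{eq:lambda}, $\lambda_p$ is a fiberwise linear function on $\calJ_p$. The open subset $\calP$ is the preimage of a product of open cones $\calJ_p^\circ\subset\calJ_p$. The cone $\calJ_p^\circ$ is defined by disjointness conditions on $\calR_p$, and by the condition that $v_p$ does not vanish at any root of $R_p$ other than $b$.

Let $\calF_p$ be the extension by zero of the pull-back of $\Lambda_p$ to $\calJ_p^\circ$. Up to shift, $\calF$ is the smooth pull-back of $\boxtimes_p\calF_p$. By hypothesis, $\xi$ maps to the zero section of $\calJ_b$. The sheaf $\calF_b$ is monodromic. By \eqref{eq:contr}, its $!$-restriction to the zero section is its $!$-direct image on $\calR_b$. It remains to show that $R\Gamma_c$ of $\calF_b$ vanishes on each fiber of $\calJ_b\to\calR_b$.

\medskip\noindent\emph{Step 4: the fibers.}
Fix a point of $\calR_b$ satisfying the disjointness conditions. There
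\[
R_b=\tau^{\rho_I}R_2,\qquad f_{i,b}=\tau^{d_i}f_{i,2},
\]
where $R_2$ and the $f_{i,2}$ are prime to $\tau$. By \eqref{eq:rho}, $\rho_I=\max(1,\max_id_i)$. Also $\sum s_id_i=0$.

Nearby polynomials factor accordingly, and we write $F_b=F_1F_2$ and $G_b=G_1G_2$. Then
\[
F_b-G_b=(F_1-G_1)F_2+G_1(F_2-G_2).
\]
Since $F_2$ and $G_1$ are coprime, $\lambda_b\mapsto(\lambda_1,\lambda_2)=(\lambda_b(\,\cdot\,F_2),\lambda_b(G_1\,\cdot\,))$ is a linear isomorphism. Thus $\Lambda_b=\Lambda_1\boxtimes\Lambda_2$, where $\Lambda_1$ and $\Lambda_2$ are defined like $\Lambda_p$.

Our fiber is the product of the spaces of $v\bmod\tau^{k\rho_I}$ and $v\bmod R_2^k$. The functional $\lambda_2$ and the open condition involve only the second factor. The functional
\[
\lambda_1(\phi)=-\Res_0(\phi\,\omega/F_1),\qquad\omega=\tau^{\rho_I-1}R_2v\,d\tau,
\]
involves only the first. As $v$ varies, $\lambda_1$ runs over the linear space of functionals defined by forms divisible by $\tau^{\rho_I-1}$.

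This linear space contains the support of $\Lambda_1$ over the point $(\tau^{d_i})_i$. To see this, write an arbitrary $\lambda_1$ as above, using some form $\omega$. For $d_i\ge2$, deform $\tau^{d_i}$ by $\tau\phi$ with $\deg\phi\le d_i-2$. Lem.~\ref{l:ns} shows that $\Res_0(\phi\,\omega/\tau^{d_i-1})=0$ on the support. Hence $\tau^{d_i-1}\mid\omega$.

Therefore, up to shift, the cohomology of the first factor is $R\Gamma_c$ of $\Lambda_1$ over all $\lambda_1$. By Lem.~\ref{l:sp}, this is the stalk of $\calT_b$ at $(\tau^{d_i})_i$. It vanishes because $I$ is killed at $b$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{th:van}}
Fix a shape with $\deg\Omega_c\le T$, and put $m=\sum_{I\ne\emptyset}n_I$. Every $D_i$ is contained in $\Omega-\Omega_\emptyset$. So
\[
m\ge|a|/2k-T\ge2T .
\]
For $\mathbf j=(j_I)_{I\ne\emptyset}$ with $0\le j_I\le e$, let $S_{\mathbf j}\subset\Pbar$ be the locus where $\min(e,\ord_{b_I}\Omega_I)=j_I$ for all $I\ne\emptyset$. Put $|\mathbf j|=\sum j_I\le T/6$.

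These loci stratify $\Pbar$. So $R\Gamma(\Pbar,\calF)$ is a successive extension of the complexes $R\Gamma(S_{\mathbf j},\iota^!\calF)$, where $\iota$ is the inclusion. Locally $S_{\mathbf j}$ is cut out by $|\mathbf j|$ equations, so $\iota^!\calF\in\pD^{\le|\mathbf j|}$. We use Artin vanishing and the amplitude estimate for direct images \cite[4.1.1, 4.2.4]{BBD}. There are two cases.

Suppose that all $j_I<e$. Then $S_{\mathbf j}/\GG_m$ is proper over the affine variety
\[
\prod_{I\ne\emptyset}\Sym^{n_I-j_I}(X-b_I).
\]
Each fiber is finite over the linear system $|K_X-\sum_{I\ne\emptyset}\Omega_I|$. By Clifford's theorem it has dimension at most $g-1-m/2$. The map $S_{\mathbf j}\to S_{\mathbf j}/\GG_m$ is affine. So the cohomology lies in degrees at most
\[
|\mathbf j|+g-1-m/2\le g-e .
\]

Suppose that $j_I=e$ for some $I$. By Prop.~\ref{p:costalk}, $\iota^!\calF$ is supported on the union of two closed subsets. The first lies over $\calD$, and has dimension at most $g-T/3\le g-|\mathbf j|-e$. On the second, $\ord_{b_I}(\Omega-\Omega_I)>e/k$. There $\dv\omega$ contains the fixed divisor
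\[
\lfloor e/k\rfloor b_I+\sum_{I'\ne\emptyset}j_{I'}b_{I'},
\]
which has degree $<\gamma$. So the second subset has dimension at most $g-|\mathbf j|-\lfloor e/k\rfloor$. The cohomology therefore lies in degrees at most $g-\lfloor e/k\rfloor$.

By Lem.~\ref{l:strat} and Lem.~\ref{l:supp}, this proves Th.~\ref{th:van}.\qed

\section{The moments}\label{s:mom}

In this section we deduce Th.~A. We assume its hypotheses, with $C$ large.

\subsection{Twisted moments and diagonal series}
Let $\mathbf B$ be a finite set of closed points of $X$, and let $B$ be the set of geometric points above them. We assume $|B|\ll_k\log g$. Then \eqref{eq:T} and the condition $e\ge k$ hold, and $|B|\le g$.

Let $P=(P_v)_{v\in\mathbf B}$ be a family of Laurent polynomials in a variable $z$. Put $P_v=1$ for $v\notin\mathbf B$, and define
\[
M(x;P)=\int_\frX\prod_vP_v(\chi(v))\prod_i\calL(x_i,\chi^{s_i})\,d\chi .
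\]
For a closed point $v$ of degree $d$, put $w_i^I=(x_i^I/\sqrt q)^d$ and $w_i=w_i^\emptyset$. Define
\[
\ell^I_v(P_v)=\oint_{|z|=1}P_v(z)\prod_i\big(1-w_i^Iz^{s_i^I}\big)^{-1}\frac{dz}{2\pi\sqrt{-1}\,z},
\qquad Z^I(x;P)=\prod_v\ell_v^I(P_v).
\]
Thus $Z^I(x;1)=Z(s^I,x^I)$. Put $\Mrec(x;P)=\sum_Ix_I^{2g-2}Z^I(x;P)$.

The functional equation $\calL(x,\chi)=\chi(K_X)x^{2g-2}\calL(x^{-1},\chi^{-1})$ gives
\begin{equation}\label{eq:FE}
M(x;P)=x_I^{2g-2}M^I(x^I;P),
\end{equation}
where $M^I$ is defined with the signs $s^I$.

We also use the coordinates $y_i=x_i^{-s_i}$, which are the same for all $(s^I,x^I)$. The functions $M(x)$ and $\Mrec(x)$ are invariant under a common rescaling of the $y_i$. Put $\Delta(x)=\prod(1-x_ix_j)$, the product being over $s_i=1$ and $s_j=-1$.

\begin{lemma}\label{l:Z}
The function $\Delta(x)Z(s,x)$ is holomorphic and bounded by $C^g$ for $|x_i|\le q^{1/8}$. The function $\Mrec$ is holomorphic where $\max|y_i/y_j|<q^{1/8}$.
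\end{lemma}
\begin{proof}
We have
\[
\ell^\emptyset_v(1)=\prod_{s_i=1,\,s_j=-1}(1-w_iw_j)^{-1}\cdot\big(1+O(q^{-3d/2})\big).
\]
There are at most $q^d+1+2gq^{d/2}$ closed points of degree $d$. So the product of the last factors converges and is at most $C^g$. The other factors give $\prod Z_X(x_ix_j/q)$, where $Z_X$ is the zeta function. Weil's theorem now gives the first claim.

Let $\mathcal N_I=\{i:s_i^I=-1\}$. As $I$ varies, this runs over all subsets of size $k$. We have $x_I=\prod_{\mathcal N_\emptyset}y_i/\prod_{\mathcal N_I}y_i$. So $\Mrec$ is a monomial times a symmetric function of $y$. That function has at most simple poles along the hyperplanes $y_i=y_j$, and by symmetry it has none.
\end{proof}

\subsubsection{Decorations as twists}
Suppose that $\frt_{i,b}$ depends only on $i$ and on the closed point $v$ below $b$. The trace functions attached to the symbols $1,0,!,*$ at $v$ multiply $\calL(x_i,\chi^{s_i})$ by
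\begin{equation}\label{eq:multipliers}
1,\qquad w_iz^{s_i},\qquad1-w_iz^{s_i},\qquad1-q^dw_iz^{s_i}
\end{equation}
respectively, where $z=\chi(v)$. Let $P_{\frt,v}$ be the product of these factors over $i$.

For $i\in I$ we have $w_iw_i^I=q^{-d}$. Multiplying a factor \eqref{eq:multipliers} formed with $(s^I,x^I)$ by $q^dw_iz^{s_i}$ gives the factor of the dual symbol, times $\pm1$ or $\pm q^d$. Since $\sum_{i\in I}s_i=0$, we conclude:
\begin{equation}\label{eq:mono}
P^I_{\frt^I,v}=\pm q^{nd}\prod_{i\in I}w_i^{-1}\cdot P_{\frt,v},\qquad\text{for some integer }|n|\le2k .
\end{equation}

For a permutation $\pi$ of $\{1,\dots,2k\}$, let $\mathbb T_\pi$ be the torus $|y_i|=3^{\pi(i)}$.

\begin{prop}\label{p:one}
Suppose that $\frt$ kills the nonempty labels at distinct points. Then on each $\mathbb T_\pi$,
\[
|M(x;P_\frt)-Z^\emptyset(x;P_\frt)|\le C^gq^{-c\gamma+C|B|}.
\]
\end{prop}
\begin{proof}
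Both functions are power series in $x$, involving only exponents $a$ with $\sum s_ia_i=0$. The first is a polynomial of degree at most $N$ in each variable. Put $h=\#J(\FF_q)$, so that $h\ge4^{-g}q^g$. By orthogonality, the coefficient of $x^a$ in $M(x;P_\frt)$ is
\begin{equation}\label{eq:coef}
\pm q^{-|a|/2}\Big(\tr\calK_0-h^{-1}\sum_{y\in J(\FF_q)}\tr\calK_y\Big),
\end{equation}
where $\tr$ is the trace of Frobenius.

Suppose $|a|\ge\gamma$. By Lem.~\ref{l:perv}, ${}^p\tau_{>0}\calK$ has a constant trace function. So we may replace $\calK$ by $\calK'$ in \eqref{eq:coef}. The complex $\calT$ has weights at most $|a|+2k|B|$. The same is true of $\calK$ by \cite{De}, and of $\calK'$ by \cite[5.4.1]{BBD}. The stalk $\calK'_0$ lies in degrees $\le-c\gamma$ by Th.~\ref{th:van}, and $R\Gamma(J,\calK')$ lies in degrees $\le g$. By Prop.~\ref{p:betti}, both have total dimension at most $C^g$. Hence \eqref{eq:coef} is at most $C^gq^{-c\gamma+C|B|}$.

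Suppose $|a|<\gamma+2k^2$. Then $\sum_{s_i=1}D_i$ has degree $<\gamma$, so $\sigma(D_\bullet)=0$ forces $\sum s_iD_i=0$. The first term of \eqref{eq:coef} is therefore exactly the coefficient of $x^a$ in $Z^\emptyset(x;P_\frt)$. Since $\#\Sym^nX(\FF_q)\le(n+1)4^gq^n$, the second term is at most
\[
C^gq^{|a|/2-g+C|B|}\le C^gq^{-c\gamma+C|B|}.
\]

Now multiply both series by $\Delta$, which has degree $2k^2$. In total degree $<\gamma+2k^2$, the coefficients of the two products agree up to the stated error. In higher degrees, the coefficients of $\Delta M$ satisfy the same bound. By Lem.~\ref{l:Z} and Cauchy's estimate, those of $\Delta Z^\emptyset$ are at most $C^gq^{C|B|-|a|/8}$. On $\mathbb T_\pi$ we have $|x^a|\le3^{2k|a|}$ and $|\Delta|\ge c$. Summing over $a$ gives the result, since $q$ is large.
\end{proof}

\subsection{A partition of unity}
Fix $x\in\mathbb T_\pi$ and a closed point $v$ of degree $d$. For a label $I$, a sign $\pm$ and $1\le m\le k$, put
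\[
\kappa^{I}_{\pm,m}(z)=z^{\pm m}\prod_{s_j^I=\mp1}(1-w_j^Iz^{\mp1}).
\]
Then $\ell_v^I(\kappa^I_{\pm,m})=0$. Up to a product of $m$ of the $w_i^I$, this polynomial is $P^I_{\frt^I,v}$ for a decoration which kills $I$ at the points above $v$. Namely, put $!$ at all indices with $s_i^I=\mp1$, put $0$ at $m$ of the other indices, and put $1$ at the rest.

\begin{lemma}\label{l:unity}
For distinct labels $I$ and $I'$, the constant polynomial $1$ is a linear combination of the $\kappa^I_{\pm,m}$ and the $\kappa^{I'}_{\pm,m}$, with coefficients of size at most $q^{Cd}$.
\end{lemma}
\begin{proof}
Put $r_I=\ell_v^I(z)/\ell_v^I(1)$. Then
\[
r_I=q^{-d/2}\Big(\sum_{j\in\mathcal N_I}y_j^d+O(C^dq^{-d})\Big).
\]
The $|y_j|$ are distinct powers of $3$, so $|r_I-r_{I'}|\ge q^{-d/2}/2$.

The polynomials $1$ and $\kappa^I_{\pm,m}$ form a basis of the span of $z^{-k},\dots,z^k$. Indeed, their matrix differs from the identity by $O(\max|w_i^I|)$. Since $\ell_v^I(z-r_I)=0$, the polynomial $z-r_I$ is a combination of the $\kappa^I_{\pm,m}$ alone, with bounded coefficients. The same holds for $I'$. Finally,
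\[
1=\frac{(z-r_I)-(z-r_{I'})}{r_{I'}-r_I}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem A}\label{ss:proofA}
By Weil's bound we can choose distinct closed points of degree $O(\log g)$, one for each unordered pair of distinct labels. Let $\mathbf B$ be the set of these points. Fix $x\in\mathbb T_\pi$. Apply Lem.~\ref{l:unity} at each $v\in\mathbf B$ to the corresponding pair, and multiply out.

This writes $M(x)-\Mrec(x)$ as a linear combination of $O_k(1)$ differences
\[
M(x;P)-\Mrec(x;P),
\]
with coefficients of size at most $q^{C|B|}$. In each of them, every $P_v$ is a polynomial $\kappa^I_{\pm,m}$, where $I$ is one of the two labels attached to $v$. We say that this $I$ is killed at $v$.

Of any two labels, at least one is killed. So there is a label $I_0$ such that all the others are killed, necessarily at distinct points. For $I\ne I_0$ we have $Z^I(x;P)=0$. By \eqref{eq:FE},
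\[
M(x;P)-\Mrec(x;P)=x_{I_0}^{2g-2}\big(M^{I_0}(x^{I_0};P)-Z^{I_0}(x;P)\big).
\]
By \eqref{eq:mono}, up to a scalar of size at most $q^{C|B|}$, the family $P$ comes from a decoration for the data $(s^{I_0},x^{I_0})$. This decoration kills every nonempty label for $s^{I_0}$. So Prop.~\ref{p:one} applies. Since $|B|\ll_k\log g$ and $\gamma\ge C\log g$, we obtain
\[
|M(x)-\Mrec(x)|\le C^gq^{-c\gamma}\qquad\text{on every }\mathbb T_\pi .
\]

By Lem.~\ref{l:Z}, the function $M-\Mrec$ is holomorphic on a logarithmically convex Reinhardt domain containing all these tori. The logarithm of its maximum on the torus $|y_i|=e^{t_i}$ is a convex function of $(t_i)$. Averaging over $\pi$ gives the same bound on a torus whose radii are all equal. Rescaling $y$ gives it on the unit torus.\qed

\appendix

\section{Generalities on nearby cycles}\label{s:app}

In this appendix we record a stationary phase formalism. It is a reformulation of Verdier's specialization \cite{Ve} and of the Fourier transform \cite{La}. Lem.~\ref{l:sp} is an $\ell$-adic relative of dimensional reduction \cite{Da}.

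\subsection{The functor $\Phi_W$}
Let $\Psi$ denote nearby cycles over the henselization of $\AAA^1$ at $0$, with parameter $\varepsilon$. Let $\calL_\psi$ be a nontrivial Artin--Schreier sheaf. For a function $W$ on a variety $Y$ and a complex $\calG$ on $Y$, put
\[
\Phi_W(\calG)=\Psi\big(\calG\otimes\calL_\psi(W/\varepsilon)\big).
\]
This is a constructible complex on $Y$. The functor $\Phi_W$ commutes with smooth pull-back and proper direct image. By Gabber's theorems \cite[4.5, 4.7]{Il}, it is $t$-exact and satisfies the K\"unneth formula
\[
\Phi_{W_1+W_2}(\calG_1\boxtimes\calG_2)\cong\Phi_{W_1}(\calG_1)\boxtimes\Phi_{W_2}(\calG_2).
\]

We use the following principle. Suppose that $\GG_a$ acts on a scheme over the trait and fixes a point $y$ of the special fiber. Suppose that a complex $\calG'$ on the generic fiber pulls back to $\calL_\psi\boxtimes\calG'$ under the action map. Then $\Psi(\calG')_y=0$. Indeed, by smooth base change, the constant complex on $\GG_a$ with this stalk is isomorphic to its tensor product with $\calL_\psi$.

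\begin{lemma}\label{l:ns}
Suppose that $\calG$ is pulled back along $\varpi:Y\to Y'$, and that the map $(\varpi,W):Y\to Y'\times\AAA^1$ is smooth at $y$. Then $\Phi_W(\calG)_y=0$.
\end{lemma}
\begin{proof}
By smooth base change we may take $Y=Y'\times\AAA^1$, with $W$ the second coordinate. Let $t\in\GG_a$ act by $W\mapsto W+\varepsilon t$, and apply the principle.
\end{proof}

\subsection{Monodromic complexes}
A complex on a cone is \emph{monodromic} if its cohomology sheaves are tame and lisse along the $\GG_m$-orbits. Let $\varpi$ be a vector bundle projection with zero section $o$. For monodromic $\calG$ we have \cite{Ve}
\begin{equation}\label{eq:contr}
\varpi_*\calG\cong o^*\calG,\qquad\varpi_!\calG\cong o^!\calG .
\end{equation}
Let $\varpi$ be a $\GG_m$-torsor instead, and let $j$ be its inclusion in the associated line bundle. Since $o^!j_!=o^*j_*[-1]$, it follows that
\begin{equation}\label{eq:torsor}
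\varpi_!\calG\cong\varpi_*\calG[-1].
\end{equation}

\begin{lemma}\label{l:sp}
Let $f:Y\to\AAA^m$ be a morphism, and let $\lambda$ run over the dual space of $\AAA^m$. Put $\Lambda=\Phi_{\langle\lambda,f\rangle}(\calG\boxtimes\Ql[m])$. Then $\Lambda$ is supported on $\{f=0\}$ and is monodromic in $\lambda$. For $f(y)=0$,
\[
R\Gamma_c(\{y\}\times\AAA^m,\Lambda)\cong\calG_y[-m].
\]
If $f$ is the identity and $\calG=\Ql[m]$, then $\Lambda$ is the rank one skyscraper sheaf at the origin.
\end{lemma}
\begin{proof}
The support claim follows from Lem.~\ref{l:ns}. Let $\calG'(y,\eta)$ be the direct image of $\calG$ under the graph embedding of $f$. Let $\varpi$ be the projection which forgets $\eta$. Then
\[
\Lambda=\varpi_!\Psi\big(\calG'(y,\eta)\otimes\calL_\psi(\langle\lambda,\eta\rangle/\varepsilon)\big)[m].
\]

We claim that $\varpi_!$ commutes with $\Psi$ on any complex of the form
\[
\calG''(y,\eta,\varepsilon)\otimes\calL_\psi(\langle\lambda,\eta\rangle/\varepsilon^n),\qquad n\in\{0,1\}.
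\]
Extend the complex by zero to $\eta\in\PP^m$. Near a point at infinity, after reordering the coordinates, $1/\eta_1$ is regular and vanishes at that point. Let $t\in\GG_a$ act by $\lambda_1\mapsto\lambda_1+\varepsilon^nt/\eta_1$. The principle shows that the nearby cycles vanish at infinity. The claim follows by proper base change.

Apply the claim with $n=1$, substitute $\varepsilon\eta$ for $\eta$, and apply it with $n=0$. We find that $\Lambda$ is the Fourier transform in $\eta$ of $\Psi(\calG'(y,\varepsilon\eta))$. This last complex is Verdier's specialization of $\calG'$ along $\{\eta=0\}$. It is monodromic, and its restriction to $\eta=0$ is $\calG'|_{\eta=0}$. These are (SP1) and (SP5) of \cite[\S8]{Ve}; see \cite[\S1.4, \S3]{Va} for a detailed proof of the latter.

The Fourier transform preserves monodromic complexes, and it turns restriction to $\eta=0$ into $R\Gamma_c[m]$. In the last case of the lemma, the specialization is the constant sheaf on $\{0\}\times\AAA^m$.
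\end{proof}

\end{document}
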